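# Spinors and higher higher Teichmüller spaces of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a single cocompact lattice in $\mathrm{Spin}_0(4,1)$ has higher higher Teichmüller spaces in all the groups $\mathrm{Sp}(r,r)$, $\mathrm{SU}(2r,2r)$ and $\mathrm{SO}_0(4r,4r)$ with $r\ge3$. These are connected components of the representation variety that consist entirely of faithful Anosov representations, and whose generic point is Zariski dense. In the two general families known so far, which come from convex projective and pseudohyperbolic geometry, the rank of the target is bounded by the dimension of the manifold. For non-uniform lattices in $\mathrm{Spin}_0(6,1)$ we obtain components of discrete and faithful representations in $\mathrm{Sp}(16r,\mathbb R)$ and $\mathrm{SO}^*(8r)$ as well. The main step holds for closed hyperbolic manifolds of any even dimension: every bending of a spinor representation, however large, is Anosov. We also show that these representations are extremal for a Milnor–Wood inequality.

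## 1. Introduction

If $\Gamma$ is a closed surface group and $G$ is a split or Hermitian simple Lie group, of any rank, then $\mathrm{Hom}(\Gamma,G)$ has connected components consisting entirely of discrete and faithful representations. Wienhard [Wie18, §14] asked how far this phenomenon extends to manifolds of dimension $n\ge3$. Following Beyrer–Kassel [BK25], such a component is called a *higher higher Teichmüller space* if it is not a single conjugacy class. The interesting ones contain Zariski dense representations.

Two general families are known. The first consists of holonomies of convex projective structures, with $G=\mathrm{PGL}(n+1,\mathbb R)$ (Koszul and Benoist, see [Ben05]). The second consists of $\mathbb H^{n,q}$-convex cocompact representations, with $G=\mathrm{PO}(n,q+1)$ ([Bar15], and [BK25], which uses [SST23]). A construction of Rungi [Run25] places the two in the same framework. A hyperbolic affine sphere and its conormal map sweep out a spacelike $(n+1)$-submanifold of $\mathbb H^{n+1,n}$, so both families are governed by spacelike submanifolds of the largest possible dimension. In both, the real rank of $G$ is at most $n$.

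The aim of this work is to construct higher higher Teichmüller spaces outside this framework. We are not aware of earlier examples in which $G$ is unitary, symplectic or quaternionic of large rank. Nor do we know of a closed orbifold of dimension at least three with such spaces, containing Zariski dense representations, in simple groups of unbounded rank.

### 1.1. The components

The spin representation identifies $\mathrm{Spin}_0(4,1)$ with $\mathrm{Sp}(1,1)$. The sum of $r$ copies of it, viewed over the quaternions, the complex numbers or the reals, takes values in $\mathrm{Sp}(r,r)$, $\mathrm{SU}(2r,2r)$ or $\mathrm{SO}_0(4r,4r)$. We call its restriction to a lattice the *spinor representation*.

**Theorem A** (Theorem 4.2). *For every $b\ge3$ there is a cocompact lattice $\Gamma<\mathrm{Spin}_0(4,1)$ with the following property. Let $r\ge3$, let $G$ be one of*
$$\mathrm{Sp}(r,r),\qquad \mathrm{SU}(2r,2r),\qquad \mathrm{SO}_0(4r,4r),$$
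*and let $\mathcal C$ be the connected component of the spinor representation in $\mathrm{Hom}(\Gamma,G)$. Then:*

1. *every representation in $\mathcal C$ is discrete, faithful and Anosov;*
2. *$\mathcal C/G$ is homeomorphic to $\mathfrak o(r)^b/\mathrm O(r)$, $\mathfrak u(r)^b/\mathrm U(r)$ or $\mathfrak{sp}(r)^b/\mathrm{Sp}(r)$, respectively;*
3. *the representations in an open and dense subset of $\mathcal C$ are Zariski dense.*

The other classical Hermitian groups of unbounded rank appear in dimension six.

**Theorem B** (Theorem 4.2). *Let $r\ge3$ and let $G$ be $\mathrm{SO}^*(8r)$, $\mathrm{SU}(4r,4r)$ or $\mathrm{Sp}(16r,\mathbb R)$. There is a non-uniform lattice $\Gamma<\mathrm{Spin}_0(6,1)$ such that $\mathrm{Hom}(\Gamma,G)$ has a connected component that consists entirely of discrete and faithful representations, is not a single conjugacy class, and contains Zariski dense representations.*

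No condition is imposed at the cusps in Theorem B. The lattices in both theorems are explicit and come from reflection groups, as do the examples of Lee–Marquis [LM19] used in [BK25]. In particular they have torsion.

### 1.2. Bending

A closed hyperbolic manifold with a totally geodesic hypersurface can be bent in any Lie group, using the centralizer of the hypersurface group (Johnson–Millson [JM87]). Small bendings are always discrete, whereas large ones usually are not. Spinor representations, which are defined in every even dimension in Section 2.1, behave differently.

**Theorem C** (Theorems 3.2 and 3.4). *Let $n\ge4$ be even and let $\Gamma<\mathrm{Spin}_0(n,1)$ be any cocompact lattice. Every bending of a spinor representation of $\Gamma$ along disjoint totally geodesic hypersurfaces is discrete, faithful and Anosov.*

The idea is the following. Each vector $w\in\mathbb R^{n,1}$ defines a quadratic form $q_w$ on spinors, and these forms increase along nested half-spaces of $\mathbb H^n$. When $n$ is even, $q_w$ is given by the volume element of $w^\perp$, which lies in the algebra spanned by the hypersurface group. So every element of the centralizer preserves $q_w$, and the monotonicity survives bending. For our lattices we then show that every deformation is a bending.

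Cutting a Coxeter polytope into simplices in order to describe its deformations is an idea from convex projective geometry [Mar10, CLM22]. Detecting hyperbolicity by monotone quadratic forms goes back to Lewowicz [Lew80]. Spin representations have been used by Evans–Riestenberg [ER25] to build transverse spheres in flag manifolds, and by Kannaka–Kobayashi [KK25] to produce Zariski dense small deformations.

### 1.3. A Milnor–Wood inequality

For $n=2$, spinor representations are maximal in the sense of Burger–Iozzi–Wienhard [BIW10]. This has an analogue in all even dimensions. Given a closed oriented $2m$-manifold $M$ and $\rho:\pi_1M\to\mathrm U(p,q)$, let $\mathrm{sign}(M,\rho)$ be the signature of the intersection form on $H^m(M;\mathbb C^{p+q}_\rho)$.

**Theorem D** (Theorem 4.3). *If $M$ is hyperbolic, then $|\mathrm{sign}(M,\rho)|\le(p+q)\,|\chi(M)|$. Equality holds on the whole connected component of any complex spinor representation.*

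The use of twisted signatures to bound Betti numbers of finite covers appears in Gromov's work [Gro96]. The sharp constant comes from a theorem of Boschheidgen and Jaikin-Zapirain [BJ22].

We do not prove the analogue of Theorem A for torsion-free lattices. For those, Theorem C controls the bending locus and Theorem D holds on the whole component, but we do not know whether the remaining deformations are discrete.

### Structure of the paper

Section 2 contains the preliminaries on spinors and on representations. Section 3 studies bending: it proves Theorem C and a criterion for Zariski density. Section 4 constructs the lattices and proves Theorems A, B and D. Appendix A contains a vanishing result for the cohomology of reflection groups.

## 2. Preliminaries

### 2.1. Spinor spaces

Throughout, $n=2m\ge4$ and $\varepsilon=(-1)^m$. Let $E=\mathbb R^{n,1}$, with orthonormal basis $e_0,\dots,e_n$ and $\langle e_0,e_0\rangle=-1$. Let $\mathbb H^n\subset E$ be the sheet of the hyperboloid containing $e_0$. We write $\mathbf H$ for the quaternions.

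Let $\mathcal A$ be the even part of the Clifford algebra of $E$, with the convention $x^2=\langle x,x\rangle$. The group $\mathrm{Spin}_0(n,1)\subset\mathcal A$ is generated by the products of two spacelike unit vectors, and it acts on $E$ by conjugation. The algebra $\mathcal A$ is generated by the $n$ anticommuting involutions $e_0e_i$, so it is central simple. It is $M_2(\mathbf H)$ for $n=4$ and $M_4(\mathbf H)$ for $n=6$.

Since $\dim E$ is odd, the element $\omega=e_0e_1\cdots e_n$ is odd and central. We set
$$c(x)=x\,\omega\in\mathcal A,\qquad\text{so that}\qquad c(x)c(y)=-\varepsilon\,xy .$$
Let $\mathcal A_j$ be the span of the products of $j$ distinct elements $c(e_i)$. Then $\mathcal A_j=\mathcal A_{n+1-j}$, and
$$\mathcal A=\mathcal A_0\oplus\dots\oplus\mathcal A_m,\qquad \mathcal A_j\cong\Lambda^jE. \tag{1}$$
The summands are absolutely irreducible and pairwise non-isomorphic representations of $\mathrm{Spin}_0(n,1)$. The Lie algebra of this group is $\mathfrak s=\mathcal A_2$.

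**Definition 2.1.** A *spinor space* is a non-zero finite-dimensional right vector space $V$ over $\mathbb K=\mathbb R$, $\mathbb C$ or $\mathbf H$, with a $\mathbb K$-linear left action of $\mathcal A$.

The elements $c(e_i)$ generate a finite group. We fix a positive definite Hermitian product $(\cdot,\cdot)$ on $V$ invariant under this group, and denote its adjoint by $*$. We define
$$h(s,t)=(c(e_0)^{-1}s,t),\qquad q_x(s)=h(c(x)s,s)\quad(x\in E).$$

**Lemma 2.2.** *The dimension of $V$ is even, say $2N$, and the following hold.*

1. *The form $h$ is $\varepsilon$-Hermitian and $\mathrm{Spin}_0(n,1)$-invariant. The $h$-adjoint of $c(x)$ is $\varepsilon c(x)$.*
2. *The form $q_x$ is real valued and linear in $x$, and $q_{gx}(gs)=q_x(s)$ for $g\in\mathrm{Spin}_0(n,1)$.*
3. *The form $q_x$ is positive definite for $x\in\mathbb H^n$, non-negative for $x$ future causal, and of signature $(N,N)$ for $x$ spacelike.*

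*Proof.* We have $c(e_0)^*=c(e_0)^{-1}=\varepsilon c(e_0)$, so $h$ is $\varepsilon$-Hermitian. The operators $\tau_i=c(e_0)^{-1}c(e_i)=-e_0e_i$, for $i\geq 1$, are anticommuting unitary involutions, hence self-adjoint. For $x=(x_0,x')$, the operator
$$c(e_0)^{-1}c(x)=x_0+\sum_{i\ge1}x_i\tau_i$$
is therefore self-adjoint, with eigenvalues $x_0\pm|x'|$ of equal multiplicity. This gives (3) and the formula for the $h$-adjoint of $c(x)$. It follows that the $h$-adjoint of $xy$ is $yx$, which equals $(xy)^{-1}$ when $x,y$ are spacelike unit vectors. Hence $h$ is invariant, and (2) follows. ∎

Let $G$ be the identity component of the isometry group of $h$, where we also require determinant one if $\mathbb K=\mathbb C$. Let $\mathfrak g$ be its Lie algebra. The embedding $\rho_0:\mathrm{Spin}_0(n,1)\to G$ is the *spinor representation*.

Let $\mathcal B$ be the commutant of $\mathcal A$ in $\mathrm{End}_{\mathbb K}V$. Since $\mathcal A$ is central simple,
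$$\mathrm{End}_{\mathbb K}V=\mathcal A\otimes_{\mathbb R}\mathcal B. \tag{2}$$
On $\mathcal B$ the $h$-adjoint agrees with $*$. We set
$$Z=G\cap\mathcal B,\qquad J=\{a\in\mathcal B\mid a^*=-\varepsilon a\}.$$
Then $Z$ is the centralizer of $\rho_0$, and it is compact. Moreover $c(E)J=\mathfrak g\cap(\mathcal A_1\otimes\mathcal B)$. If $V$ is the sum of $r$ simple modules and $n=4$ or $6$, we obtain the following groups.

| $\mathbb K$ | $\mathcal B$ | $G$ for $n=4$ | $G$ for $n=6$ |
|---|---|---|---|
| $\mathbf H$ | $M_r(\mathbb R)$ | $\mathrm{Sp}(r,r)$ | $\mathrm{SO}^*(8r)$ |
| $\mathbb C$ | $M_r(\mathbb C)$ | $\mathrm{SU}(2r,2r)$ | $\mathrm{SU}(4r,4r)$ |
| $\mathbb R$ | $M_r(\mathbf H)$ | $\mathrm{SO}_0(4r,4r)$ | $\mathrm{Sp}(16r,\mathbb R)$ |

The space $J$ consists of the skew-Hermitian matrices for $n=4$ and of the Hermitian matrices for $n=6$.

### 2.2. The centralizer of a hyperplane

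For a spacelike unit vector $w$, let $\mathcal A^w\subset\mathcal A$ be the even Clifford algebra of $w^\perp$, and let $Z_w$ be its centralizer in $G$.

**Lemma 2.3.**

1. *The group $Z_w$ preserves $q_w$.*
2. *The map $(a,k)\mapsto\exp(c(w)a)\,k$ is a homeomorphism $J\times Z\to Z_w$.*
3. *For $y\in w^\perp\cap\mathbb H^n$ and $a\in J$ we have $q_y(\exp(c(w)a)s)\ge e^{-2\|a\|}q_y(s)$.*

*Proof.* Up to sign, $c(w)$ is the product of an orthonormal basis of $w^\perp$. As $n$ is even, it lies in $\mathcal A^w$. So $Z_w$ commutes with $c(w)$ and preserves $h$, which proves (1).

For the other statements we may assume that $w=e_n$ and $y=e_0$. Then $c(w)$ is unitary, which gives (3). By (1) of Section 2.1, the commutant of $\mathcal A^w$ in $\mathcal A$ is spanned by $1$ and $c(w)$. Hence $Z_w=G\cap(\mathcal B\oplus c(w)\mathcal B)$.

Let $z=e^Xk$ be the Cartan decomposition in $G$ of an element of $Z_w$, with $X^*=X$ and $k$ unitary. Since $\mathcal A^w$ is stable under $*$, both $X$ and $k$ commute with it. Now $X$ is self-adjoint and $h$-skew, so it anticommutes with $c(e_0)$. Thus $X\in c(w)J$. Similarly $k$ commutes with $c(e_0)$, so $k\in Z$. Conversely, the elements of $c(w)J$ are self-adjoint. So (2) follows from the uniqueness of the Cartan decomposition. ∎

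### 2.3. Representations

Let $\sigma_1(g)\ge\dots\ge\sigma_{2N}(g)$ be the singular values of $g\in G$. They satisfy $\sigma_{N+1}=\sigma_N^{-1}$. We call a representation $\rho:\Gamma\to G$ of a finitely generated group *Anosov* if there are $C,\kappa>0$ such that
$$\sigma_N(\rho(\gamma))\ge C^{-1}e^{\kappa|\gamma|}\qquad\text{for all }\gamma\in\Gamma,$$
where $|\gamma|$ is the word length. By [KLP18, BPS19], this is equivalent to the usual Anosov property in $\mathrm{GL}(V)$ with respect to the stabilizer of an $N$-plane.

We will also use Weil's theorem [Wei64]: if $\Delta$ is finitely generated and $H^1(\Delta,\mathfrak g_{\mathrm{Ad}\rho})=0$, then the conjugacy class of $\rho$ is open in $\mathrm{Hom}(\Delta,G)$.

## 3. The main construction

### 3.1. Bending along walls

Let $\Gamma<\mathrm{Spin}_0(n,1)$ be a lattice.

**Definition 3.1.** A *system of walls* is a non-empty, locally finite, $\Gamma$-invariant family $\mathcal W$ of pairwise disjoint hyperplanes of $\mathbb H^n$. The components of its complement are the *pieces*. We require that $\mathcal W/\Gamma$ be finite, that each wall have finite volume modulo its stabilizer, and that each piece be bounded by at least three walls.

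If $\Gamma$ is cocompact, the last three requirements are automatic, and the distance between distinct walls is bounded below. The basic example is the family of lifts of finitely many disjoint closed totally geodesic hypersurfaces.

Let $a:\mathcal W\to J$ be a $\Gamma$-invariant function, and fix a piece $P_0$. Since the adjacency graph of the pieces is a tree, there are unique elements $g_P\in G$ with $g_{P_0}=1$ and
$$g_{P'}=g_P\exp\big(c(w)\,a(w^\perp)\big) \tag{3}$$
whenever $w$ is the unit normal to a wall, pointing from $P$ to an adjacent piece $P'$. Set $\rho_a(\gamma)=g_{\gamma P_0}\,\rho_0(\gamma)$. Then
$$g_{\gamma P}=\rho_a(\gamma)\,g_P\,\rho_0(\gamma)^{-1}, \tag{4}$$
because the two sides agree at $P_0$ and satisfy the same recursion. It follows that $\rho_a:\Gamma\to G$ is a representation. We call it the *bending* of $\rho_0$ with parameter $a$. On the stabilizer of a piece $P$ it equals $g_P\rho_0g_P^{-1}$.

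For a unit normal $w$ to a wall, define the quadratic form
$$Q_w=q_w\circ g_P^{-1},$$
where $P$ is a piece adjacent to that wall. By Lemma 2.3(1), it does not matter which of the two pieces we take. By (4),
$$Q_{\gamma w}=Q_w\circ\rho_a(\gamma)^{-1}. \tag{5}$$

A *chain* is a sequence $w_0,\dots,w_l$ of unit normals to the walls crossed successively by a path without backtracking in the tree of pieces, each pointing in the direction of travel. Along any chain,
$$Q_{w_0}\le Q_{w_1}\le\dots\le Q_{w_l}. \tag{6}$$
Indeed, $-w_j$ and $w_{j+1}$ are outward normals to disjoint walls of a piece $P$. So $\langle w_j,w_{j+1}\rangle\ge1$, and $w_{j+1}-w_j$ is causal. It is future directed because it pairs negatively with the points of $P$. Hence $Q_{w_{j+1}}-Q_{w_j}=q_{w_{j+1}-w_j}\circ g_P^{-1}\ge0$.

**Theorem 3.2.** *Every bending $\rho_a$ is discrete and faithful.*

*Proof.* Fix outward unit normals $u_1,u_2,u_3$ to three walls of $P_0$. The forms $q_{u_i}$ are indefinite. So there is a neighbourhood $\mathcal U$ of $1$ in $G$ such that, for $g\in\mathcal U$, none of the forms $q_{u_i}+q_{u_i}\circ g^{-1}$ is non-negative. Shrinking $\mathcal U$, we may assume that $\rho_0(\gamma)\in\mathcal U$ only for $\gamma=1$.

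Suppose that $\gamma P_0\ne P_0$, and let $w_1,\dots,w_l$ be the chain from $P_0$ to $\gamma P_0$. Choose $u\in\{u_1,u_2,u_3\}$ with $u\neq w_1$ and $\gamma u\ne-w_l$. Then $-u,w_1,\dots,w_l,\gamma u$ is a chain. By (5) and (6),
$$-q_u\le q_u\circ\rho_a(\gamma)^{-1},$$
so $\rho_a(\gamma)\notin\mathcal U$. If instead $\gamma P_0=P_0$, then $\rho_a(\gamma)=\rho_0(\gamma)$. Hence $\rho_a(\gamma)\in\mathcal U$ only for $\gamma=1$. ∎

### 3.2. The Anosov property

We now make (6) quantitative. The estimate has to account both for the distance between consecutive walls and for the distance travelled along each wall.

**Lemma 3.3.** *Suppose that $\Gamma$ is cocompact, and fix $a$. There is $\kappa>0$ such that, for every chain $w_0,\dots,w_l$ and every $s\in V$ with $Q_{w_0}(s)\ge0$,*
$$Q_{w_l}(s)\ge e^{\kappa D}\,Q_{w_0}(s),$$
*where $D$ is the distance between the first and the last wall.*

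*Proof.* Let $\delta>0$ be a lower bound for the distance between distinct walls. By (6), $Q_{w_j}(s)\ge0$ for all $j$. Fix $j<l$ and write $w=w_j$. Let $P$ and $P'$ be the pieces before and after this wall, and put $t=g_P^{-1}s$ and $t'=g_{P'}^{-1}s$.

Let $d$ be the length of the common perpendicular to the next wall, and let $y\in w^\perp$ be its foot. Then $w_{j+1}=\cosh(d)\,w+\sinh(d)\,y$, so
$$Q_{w_{j+1}}(s)=\cosh(d)\,q_w(t')+\sinh(d)\,q_y(t'). \tag{7}$$
Since $y-w$ is future causal, $q_y\ge q_w$. Therefore
$$Q_{w_{j+1}}(s)\ge e^{d}\,Q_{w_j}(s). \tag{8}$$

Now suppose that $j\ge1$. Let $x\in w^\perp$ be the foot of the common perpendicular to the previous wall, whose length is $d'\ge\delta$. Then $w_{j-1}=\cosh(d')\,w-\sinh(d')\,x$. The inequality $Q_{w_{j-1}}(s)\ge0$ gives
$$q_w(t)\ge\tanh(\delta)\,q_x(t).$$
Write $y=\cosh(\ell)\,x+\sinh(\ell)\,v$, where $\ell=\mathrm{dist}(x,y)$ and $v$ is a unit vector orthogonal to $x$ and $w$. The vectors $x+\cos(\theta)v+\sin(\theta)w$ are future null, so $q_v^2+q_w^2\le q_x^2$. Hence $|q_v(t)|\le q_x(t)/\cosh\delta$, and
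$$q_y(t)\ge\Big(1-\frac1{\cosh\delta}\Big)\cosh(\ell)\,q_x(t)\ge\frac12\Big(1-\frac1{\cosh\delta}\Big)e^{\ell}\,Q_{w_j}(s).$$
The function $a$ takes finitely many values. So (7) and Lemma 2.3(3) give a constant $c_0>0$, depending only on $\delta$ and $a$, such that
$$Q_{w_{j+1}}(s)\ge c_0\,e^{d+\ell}\,Q_{w_j}(s). \tag{9}$$

Choose $\kappa\in(0,1)$ with $c_0^\kappa e^{(1-\kappa)\delta}\ge1$. The geometric mean of (8) and (9), with weights $1-\kappa$ and $\kappa$, gives
$$Q_{w_{j+1}}(s)\ge e^{\kappa(d+\ell)}Q_{w_j}(s).$$
We multiply these inequalities, using (8) for $j=0$. The lengths $d$ and $\ell$ add up to the length of a path from the first wall to the last one, which is at least $D$. ∎

**Theorem 3.4.** *If $\Gamma$ is cocompact, every bending $\rho_a$ is Anosov.*

*Proof.* Fix $o\in\mathbb H^n$ and two distinct walls. Their boundaries at infinity are disjoint. Hence every point of $\mathbb H^n$ has uniformly bounded Gromov product at $o$ with all the points of at least one of the two walls.

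Given $\gamma$, choose such a wall $H$ for the point $\gamma o$, and such a wall $H'$ for $\gamma^{-1}o$. By the hyperbolicity of $\mathbb H^n$,
$$\mathrm{dist}(H,\gamma H')\ge\mathrm{dist}(o,\gamma o)-C,$$
with $C$ independent of $\gamma$. For all but finitely many $\gamma$, there is thus a chain $w,\dots,\gamma w'$ from $H$ to $\gamma H'$, where $w$ and $w'$ belong to a fixed set of four vectors. By Lemma 3.3 and (5),
$$Q_{w'}(\rho_a(\gamma)^{-1}s)\ge e^{\kappa(\mathrm{dist}(o,\gamma o)-C)}\,Q_w(s)$$
for all $s$ in a fixed $N$-dimensional subspace on which $Q_w$ is positive definite. By the min-max principle, $\sigma_N(\rho_a(\gamma)^{-1})^2\ge c_1e^{\kappa\,\mathrm{dist}(o,\gamma o)}$ for a uniform $c_1>0$. As $\Gamma$ is cocompact, $\mathrm{dist}(o,\gamma o)$ is coarsely proportional to $|\gamma|$. ∎

### 3.3. Zariski density

In this subsection $n=4$ or $6$, and $r\ge3$. Then $J$ generates $\mathcal B$ as an associative algebra.

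**Lemma 3.5.** *The Lie algebra $\mathfrak g$ is generated by $\mathfrak s$ and $c(E)J$. If $n=4$, it is generated by $\mathfrak s$ and three subspaces $c(E)a_1$, $c(E)a_2$, $c(E)a_3$, for suitable $a_i\in J$.*

*Proof.* Let $\mathfrak h$ be the subalgebra generated by $\mathfrak s$ and $c(E)J$, and let $\mathfrak m$ be its orthogonal space for the Killing form. Then $\mathfrak m$ is an $\mathfrak h$-module. By the decompositions (1) and (2), we have $\mathfrak m=\bigoplus_{j\le m}\mathcal A_j\otimes B_j$ for some subspaces $B_j\subset\mathcal B$. Since $\mathfrak h$ contains the whole $\mathcal A_1$-isotypic part of $\mathfrak g$, we have $B_1=0$.

Let $u$ be a product of $j$ distinct elements $c(e_i)$. Let $v=c(e_k)$, $a\in J$ and $\beta\in B_j$. Then $\mathfrak m$ contains
$$[va,u\beta]=\begin{cases}vu\,(a\beta+(-1)^j\beta a),\quad vu\in\mathcal A_{j-1},&\text{if $v$ is a factor of $u$},\\[2pt] vu\,(a\beta-(-1)^j\beta a),\quad vu\in\mathcal A_{j+1},&\text{otherwise.}\end{cases}$$

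- If $j=0$, then $\beta$ commutes with $J$. So it is central in $\mathfrak g$, and $\beta=0$.
- If $j=2$, then $\beta$ anticommutes with $J$. For $n=6$ we have $1\in J$, so $\beta=0$. For $n=4$, the element $\beta$ both commutes and anticommutes with $[J,J]\subset J$. So $\beta[J,J]=0$, and again $\beta=0$.
- If $j=3$ and $n=6$, then $\beta$ commutes with $J$, because $B_2=0$. So $B_3$ lies in the centre of $\mathcal B$. Since $\mathcal A_4=\mathcal A_3$, we also have $2a\beta\in B_3$ for all $a\in J$. This forces $\beta=0$.

Thus $\mathfrak m=0$, which proves the first statement.

Now let $n=4$. Then $J$ is a compact Lie algebra whose centre has dimension at most one. Since semisimple Lie algebras are generated by two elements [Kur51], so is $J$. Let $a_1,a_2$ be generators and put $a_3=[a_1,a_2]$. Let $J'$ be the space of all $a\in J$ such that $c(E)a$ lies in the subalgebra generated by $\mathfrak s$ and the three subspaces $c(E)a_i$.

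The identity $[c(e_0)a,c(e_0)a']=[a,a']$ shows that $[[J',J'],J']\subset J'$. Hence $I=J'\cap[J',J']$ is normalized by $J'$, so it is an ideal of $J$. It contains $a_3$, so $J/I$ is abelian. Thus $J'$ contains $[J,J]$, $a_1$ and $a_2$, and therefore $J'=J$. ∎

**Proposition 3.6.** *Let $b=|\mathcal W/\Gamma|$. Suppose that $b\ge\dim J$, or that $n=4$ and $b\ge3$. Then $\rho_a$ is Zariski dense for all $a$ in an open and dense subset of $J^b$.*

*Proof.* By Borel's density theorem, the Lie algebra of the Zariski closure of the stabilizer of a piece contains two distinct conjugates of $\mathfrak{so}(n-1,1)$. This is a maximal subalgebra of $\mathfrak s$, so the stabilizer is Zariski dense in $\mathrm{Spin}_0(n,1)$. Hence the Lie algebra of the Zariski closure of $\rho_a(\Gamma)$ contains the subalgebra $\mathfrak h_a$ generated by all the $\mathrm{Ad}(g_P)\mathfrak s$.

The set of $a$ with $\mathfrak h_a\ne\mathfrak g$ is a closed real analytic subset of $J^b$. It suffices to find one point outside it. By Lemma 3.5, we can choose $a$ so that $\mathfrak s$ and the subspaces $c(E)a_i$ generate $\mathfrak g$. Consider the parameter $ta$. For $Y\in\mathfrak s$ and adjacent pieces $P,P'$, formula (3) gives
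$$\mathfrak h_{ta}\ni\frac{\mathrm{Ad}(g_{P'})Y-\mathrm{Ad}(g_P)Y}{t}\longrightarrow[c(w)\,a(w^\perp),Y]\qquad(t\to0).$$
Finitely many of these limits, together with $\mathfrak s$, generate $\mathfrak g$. Generating $\mathfrak g$ is an open condition, so $\mathfrak h_{ta}=\mathfrak g$ for small $t\neq0$. ∎

## 4. Applications

### 4.1. The lattices

Consider the linear Coxeter diagram with $n+1$ nodes and labels
$$[5,3,5,3]\quad(n=4),\qquad\qquad[3,3,4,3,3,3]\quad(n=6).$$
Its Gram matrix has negative determinant, and it has a positive definite principal submatrix of size $n-1$, of type $H_3$ or $B_5$. So it has signature $(n,1)$, and it defines a projective simplex in $\mathbb P(E)$.

Deleting either end node leaves an indefinite diagram. Deleting any other node, or any two nodes, leaves a positive semidefinite diagram, which is definite when $n=4$. Thus exactly two vertices of the simplex are hyperideal, and all its edges meet $\overline{\mathbb H^n}$.

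Cutting off these two vertices by their polar hyperplanes gives a Coxeter polytope $\Pi\subset\mathbb H^n$ of finite volume, a *doubly truncated orthoscheme* (see [ImH90]). It is compact for $n=4$ and non-compact for $n=6$. The two new facets are disjoint in $\mathbb H^n$, and each is orthogonal to all the facets it meets.

Let $\mathcal W$ be the set of images of the two polar hyperplanes under the reflection group of $\Pi$. These hyperplanes are pairwise disjoint, since each face of the tiling lies on at most one of them.

Fix $b\ge3$. Reflecting $\Pi$ alternately in its two new facets, we obtain a row $\Pi_1,\dots,\Pi_{b-1}$ of copies of $\Pi$. Here $\Pi_j$ lies between two walls $w_j^\perp$ and $w_{j+1}^\perp$, and we choose the unit normals $w_1,\dots,w_b$ to point along the row. The union of the row is again a Coxeter polytope.

Let $\Gamma<\mathrm{Spin}_0(n,1)$ be the preimage of the orientation preserving subgroup of its reflection group. Then $\Gamma$ is a lattice, cocompact if $n=4$. The family $\mathcal W$ is a system of walls for $\Gamma$, with $b$ orbits represented by $w_1^\perp,\dots,w_b^\perp$. Each piece is the union of the images of a copy of $\Pi$ under the reflection group of the corresponding simplex, and it has infinitely many walls.

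We attach $b+1$ bases of $E$ to this polytope.

- For $1\le j\le b-1$, the basis $\Sigma_j$ consists of the outward unit normals of the simplex that gives $\Pi_j$.
- The basis $\Sigma_0$ consists of $w_1$ and the $n$ vectors of $\Sigma_1$ orthogonal to it.
- The basis $\Sigma_b$ consists of $w_b$ and the $n$ vectors of $\Sigma_{b-1}$ orthogonal to it.

Let $\Delta_j<\Gamma$ be generated by $-1$ and the products of two elements of $\Sigma_j$. The following properties are immediate from the construction.

- **(a)** The reflections in any two vectors of $\Sigma_j$ generate a finite group.
- **(b)** The group $\Delta_j$ spans $\mathcal A$. The group $\Delta_{j-1}\cap\Delta_j$ contains a spanning set of $\mathcal A^{w_j}$, since $\Sigma_{j-1}\cap\Sigma_j$ is a basis of $w_j^\perp$.
- **(c)** The groups $\Delta_0,\dots,\Delta_b$ generate $\Gamma$. Indeed, every facet of the union has its normal in some $\Sigma_j$, and consecutive bases overlap.

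### 4.2. The components

**Lemma 4.1.** *The $G$-conjugacy class of $\rho_0|_{\Delta_j}$ is open and closed in $\mathrm{Hom}(\Delta_j,G)$.*

*Proof.* Let $\rho$ be a limit of conjugates $g_k\rho_0g_k^{-1}$ on $\Delta_j$. Since $\Delta_j$ spans $\mathcal A$, the maps $u\mapsto g_kug_k^{-1}$ converge to a unital algebra homomorphism $\phi:\mathcal A\to\mathrm{End}_{\mathbb K}V$. It extends $\rho$ and maps $\mathrm{Spin}_0(n,1)$ into $G$.

The decomposition (2) holds for $\phi(\mathcal A)$ as well. So by (1), the module $\mathfrak g_{\mathrm{Ad}\rho}$ is a sum of exterior powers of $E$. By property (a) and Proposition A.1, $H^1(\Delta_j,\mathfrak g_{\mathrm{Ad}\rho})=0$. By Weil's theorem, the conjugacy class of $\rho$ is open. It therefore contains $g_k\rho_0g_k^{-1}$ for large $k$, and so it is the conjugacy class of $\rho_0$. ∎

**Theorem 4.2.** *Let $\Gamma$ be as in Section 4.1, let $G$ be as in the table of Section 2.1, and let $\mathcal C$ be the connected component of $\rho_0$ in $\mathrm{Hom}(\Gamma,G)$.*

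1. *The component $\mathcal C$ is the set of conjugates of the bendings $\rho_a$, $a\in J^b$. The map $a\mapsto\rho_a$ induces a homeomorphism $J^b/Z\to\mathcal C/G$.*
2. *Every element of $\mathcal C$ is discrete and faithful, and it is Anosov if $n=4$.*
3. *Suppose that $r\ge3$, and that $b\ge\dim J$ if $n=6$. Then the elements of an open and dense subset of $\mathcal C$ are Zariski dense.*

*Proof.* Let $\mathcal C'$ be the set of representations whose restriction to each $\Delta_j$ is conjugate to $\rho_0|_{\Delta_j}$. By Lemma 4.1, it is open and closed. We take as base piece the one containing the interior of $\Pi_1$.

We first compute the restrictions of a bending. For $a\in J^b$, put $X_j=c(w_j)a_j$ if $1<j<b$, and $X_j=\frac12c(w_j)a_j$ if $j=1$ or $j=b$. Define $g_0,\dots,g_b$ by
$$g_1=1,\qquad g_{j-1}^{-1}g_j=\exp X_j\quad(1\le j\le b). \tag{10}$$
We claim that $\rho_a=g_j\rho_0g_j^{-1}$ on $\Delta_j$.

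For $1\le j\le b-1$ this follows from (4), since $\Delta_j$ preserves the piece containing the interior of $\Pi_j$. An element $\gamma\in\Delta_b$ sends $w_b$ to $\pm w_b$. In the first case $\rho_0(\gamma)$ commutes with $X_b$, and the claim again follows from (4). In the second case it anticommutes with $X_b$, and (4) gives
$$\rho_a(\gamma)=g_{b-1}\,e^{2X_b}\rho_0(\gamma)\,g_{b-1}^{-1}=g_b\,\rho_0(\gamma)\,g_b^{-1}.$$
The group $\Delta_0$ is treated in the same way. This proves the claim, and so $\rho_a\in\mathcal C'$.

Conversely, let $\rho\in\mathcal C'$, and write $\rho=g_j\rho_0g_j^{-1}$ on $\Delta_j$. By property (b), each $g_j$ is unique up to right multiplication by $Z$, and $g_{j-1}^{-1}g_j\in Z_{w_j}$. After conjugating $\rho$, we may assume that $g_1=1$. By Lemma 2.3(2), we can then adjust $g_0$ and $g_2,\dots,g_b$ successively, in a unique way, so that (10) holds for some $a\in J^b$. By property (c), $\rho=\rho_a$.

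The only choice made was that of $g_1$, and changing it conjugates $a$ by an element of $Z$. The conjugacy classes in Lemma 4.1 are closed, hence homeomorphic to $G/Z$. So the $g_j$ can be chosen locally as continuous functions of $\rho$, and the class of $a$ depends continuously on $\rho$. Finally, $\mathcal C'$ is the image of the connected space $G\times J^b$, so $\mathcal C'=\mathcal C$. This proves (1).

Statement (2) now follows from Theorems 3.2 and 3.4, and (3) follows from Proposition 3.6. ∎

For $n=4$, the group $Z$ acts on $J=\mathfrak o(r)$, $\mathfrak u(r)$ or $\mathfrak{sp}(r)$ with the same orbits as $\mathrm O(r)$, $\mathrm U(r)$ or $\mathrm{Sp}(r)$. This gives Theorem A, and the case $n=6$ gives Theorem B.

### 4.3. Maximality

We return to an arbitrary even dimension $n=2m$. We use two known results about a closed oriented $n$-manifold $M$ and a finite-dimensional complex representation $\rho$ of $\pi_1M$, with flat bundle $V_\rho$.

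*The twisted signature theorem* [Mey72, Lus72]. Suppose that $\rho$ takes values in $\mathrm U(p,q)$, and let $V_\rho=V_+\oplus V_-$ be a smooth orthogonal splitting into a positive and a negative subbundle. Then, up to a sign convention,
$$\mathrm{sign}(M,\rho)=2^m\big\langle\mathrm{ch}(V_+-V_-)\,\hat L(M),[M]\big\rangle, \tag{11}$$
where $\hat L(M)=1+\cdots$ is a universal polynomial in the Pontryagin classes.

*Approximation of twisted Betti numbers* ([Jai19, Theorem 1.3] and [BJ22, Theorem 1.1]). Let $M_i\to M$ be a tower of finite regular covers, of degrees $k_i$, whose fundamental groups have trivial intersection. Then
$$\lim_{i\to\infty}\frac{\dim H^m(M_i;V_\rho)}{k_i}=\dim\rho\cdot b^{(2)}_m(M). \tag{12}$$

**Theorem 4.3.** *Let $M$ be a closed oriented hyperbolic $n$-manifold, and let $\rho:\pi_1M\to\mathrm U(p,q)$. Then*
$$|\mathrm{sign}(M,\rho)|\le(p+q)\,|\chi(M)|.$$
*If $\pi_1M$ is lifted to $\mathrm{Spin}_0(n,1)$ and $V$ is a complex spinor space, then equality holds on the connected component of $\rho_0$.*

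*Proof.* The group $\pi_1M$ is residually finite, so there is a tower as above. By (11), the signature is multiplicative under finite covers. Hence
$$k_i\,|\mathrm{sign}(M,\rho)|\le\dim H^m(M_i;V_\rho).$$
Since $b_m^{(2)}(M)=|\chi(M)|$ by [Dod79], the inequality follows from (12).

For $\rho_0$, we use the Hermitian form $h$ if $m$ is even, and $ih$ if $m$ is odd. We may take for $V_\pm$, at a point $x\in\mathbb H^n$, the two eigenspaces of $c(x)$. Up to sign, $c(x)$ is the Clifford volume element of $T_x\mathbb H^n$. So if $\dim V=2^md$, then $V_\pm$ is the sum of $d$ copies of the half-spinor bundle $S^\pm$ of $M$. The class $\mathrm{ch}(S^+-S^-)$ is the Euler class of $M$ up to sign. Thus (11) gives $|\mathrm{sign}(M,\rho_0)|=2^md\,|\chi(M)|$. Finally, (11) shows that the signature is a locally constant function of $\rho$. ∎

**Corollary 4.4.** *No representation in the component of a complex spinor representation of $\pi_1M$ takes values in a proper parabolic subgroup.*

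*Proof.* Suppose that $\rho$ preserves a non-zero isotropic subspace $I$. By (11), it has the same signature as the induced representation on $I^\perp/I$. That representation has smaller dimension, which contradicts Theorem 4.3. ∎

## Appendix A. Cohomology of reflection groups

**Proposition A.1.** *Let $u_0,\dots,u_n$ be a basis of $E$ consisting of spacelike unit vectors. Suppose that the reflections in any two of them generate a finite group. Let $W$ be the group generated by these reflections, and let $\Delta<\mathrm{Spin}_0(n,1)$ be the preimage of its orientation preserving subgroup $W^+$. Then $H^1(\Delta,\Lambda^jE)=0$ for all $j$.*

*Proof.* The kernel of $\Delta\to W^+$ is finite and acts trivially. Moreover $\Lambda^jE\otimes\det\cong\Lambda^{n+1-j}E$. So Shapiro's lemma gives
$$H^1(\Delta,\Lambda^jE)=H^1(W,\Lambda^jE)\oplus H^1(W,\Lambda^{n+1-j}E).$$
It therefore suffices to show that every affine action of $W$ with linear part $\Lambda^jE$ has a fixed point. For $j=0$ this holds because $W$ is generated by involutions.

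Let $j\ge1$, and let $\iota_i$ be the contraction with $u_i$. The reflection in $u_i$ acts linearly by $\varphi\mapsto\varphi-2u_i\wedge\iota_i\varphi$, with fixed space $\ker\iota_i$. Its fixed set for the affine action is thus of the form $\{\varphi\mid\iota_i\varphi=\psi_i\}$, with $\psi_i\in\Lambda^{j-1}E$. Any two of the reflections have a common fixed point, since they generate a finite group. Hence
$$\iota_i\psi_k+\iota_k\psi_i=0\qquad\text{for all }i,k.$$
Let $u^0,\dots,u^n$ be the dual basis, and put $\varphi=\frac1j\sum_ku^k\wedge\psi_k$. Then
$$j\,\iota_i\varphi=\psi_i-\sum_ku^k\wedge\iota_i\psi_k=\psi_i+\sum_ku^k\wedge\iota_k\psi_i=\psi_i+(j-1)\psi_i .$$
So $\iota_i\varphi=\psi_i$ for all $i$, and $\varphi$ is fixed by $W$. ∎

## References

[Bar15] T. Barbot, Deformations of Fuchsian AdS representations are quasi-Fuchsian, *J. Differential Geom.* 101 (2015).

[Ben05] Y. Benoist, Convexes divisibles III, *Ann. Sci. École Norm. Sup.* 38 (2005).

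[BIW10] M. Burger, A. Iozzi, A. Wienhard, Surface group representations with maximal Toledo invariant, *Ann. of Math.* 172 (2010).

[BJ22] J. Boschheidgen, A. Jaikin-Zapirain, Twisted $L^2$-Betti numbers for sofic groups, arXiv:2201.03268.

[BK25] J. Beyrer, F. Kassel, $\mathbb H^{p,q}$-convex cocompactness and higher higher Teichmüller spaces, *Geom. Funct. Anal.* 35 (2025).

[BPS19] J. Bochi, R. Potrie, A. Sambarino, Anosov representations and dominated splittings, *J. Eur. Math. Soc.* 21 (2019).

[CLM22] S. Choi, G.-S. Lee, L. Marquis, Deformation spaces of Coxeter truncation polytopes, *J. London Math. Soc.* 106 (2022).

[Dod79] J. Dodziuk, $L^2$ harmonic forms on rotationally symmetric Riemannian manifolds, *Proc. Amer. Math. Soc.* 77 (1979).

[ER25] P. Evans, J. M. Riestenberg, Transverse spheres in flag manifolds, preprint (2025).

[Gro96] M. Gromov, Positive curvature, macroscopic dimension, spectral gaps and higher signatures, in *Functional Analysis on the Eve of the 21st Century II*, Birkhäuser (1996).

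[ImH90] H.-C. Im Hof, Napier cycles and hyperbolic Coxeter groups, *Bull. Soc. Math. Belg. Sér. A* 42 (1990).

[Jai19] A. Jaikin-Zapirain, The base change in the Atiyah and the Lück approximation conjectures, *Geom. Funct. Anal.* 29 (2019).

[JM87] D. Johnson, J. Millson, Deformation spaces associated to compact hyperbolic manifolds, in *Discrete Groups in Geometry and Analysis*, Birkhäuser (1987).

[KK25] K. Kannaka, T. Kobayashi, Deformations of standard locally homogeneous spaces, preprint (2025).

[KLP18] M. Kapovich, B. Leeb, J. Porti, A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings, *Geom. Topol.* 22 (2018).

[Kur51] M. Kuranishi, On everywhere dense imbedding of free groups in Lie groups, *Nagoya Math. J.* 2 (1951).

[Lew80] J. Lewowicz, Lyapunov functions and topological stability, *J. Differential Equations* 38 (1980).

[LM19] G.-S. Lee, L. Marquis, Anti-de Sitter strictly GHC-regular groups which are not lattices, *Trans. Amer. Math. Soc.* 372 (2019).

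[Lus72] G. Lusztig, Novikov's higher signature and families of elliptic operators, *J. Differential Geom.* 7 (1972).

[Mar10] L. Marquis, Espace des modules de certains polyèdres projectifs miroirs, *Geom. Dedicata* 147 (2010).

[Mey72] W. Meyer, Die Signatur von lokalen Koeffizientensystemen und Faserbündeln, *Bonner Math. Schriften* 53 (1972).

[Run25] N. Rungi, Equiaffine immersions and pseudo-Riemannian space forms, arXiv preprint (2025).

[SST23] A. Seppi, G. Smith, J. Toulisse, On complete maximal submanifolds in pseudo-hyperbolic space, arXiv:2305.15103.

[Wei64] A. Weil, Remarks on the cohomology of groups, *Ann. of Math.* 80 (1964).

[Wie18] A. Wienhard, An invitation to higher Teichmüller theory, *Proceedings of the ICM* (2018).
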